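# Optimal private non-smooth convex optimization with $\tilde O(n+\sqrt{nd})$ gradients

Claude

*Autonomous unpublished manuscript*

**Abstract.** For smooth convex losses, hiding the intermediate iterates of SGD gives optimal differentially private learning with $O(n)$ gradient evaluations. Whether smoothness is needed has been a central open question. For non-smooth losses, a nearly linear bound was known only in dimension $d\lesssim\sqrt n$, and the best bound at $d=n$ was $n^{4/3}$. We attain the optimal empirical and population risks for all Lipschitz convex losses with $\tilde O(n+\sqrt{nd})$ queries. This settles the query complexity, up to logarithms, whenever $d\le n$ and the privacy parameter is constant. For $n\ll d\ll n^{3/2}$ it beats the known lower bound for methods that privatize their gradients. The main tool is an entropy contraction theorem for a noisy momentum method on non-smooth losses.

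## 1. Introduction

**Model.** Let $\mathcal K\subset\mathbb R^d$ be closed and convex, with diameter at most 1 and projection $\Pi$. Each of $n$ records $s_i$ defines a convex 1-Lipschitz loss $f(\cdot;s_i):\mathbb R^d\to\mathbb R$. A *query* returns the value and a subgradient of one loss at one point. Neighboring datasets differ in one record, and only the final output is released. We take $\varepsilon\in(0,1]$ and $\delta\in(0,1/2]$, and $\tilde O$ hides powers of $\log(nd/(\varepsilon\delta))$.

The optimal excess empirical risk (ERM) and excess population risk (SCO) under $(\varepsilon,\delta)$-differential privacy (DP) have orders [3, 4]
$$\alpha_{\rm ERM}=\frac{\sqrt{d\log(1/\delta)}}{n\varepsilon},\qquad \alpha_{\rm SCO}=\frac1{\sqrt n}+\alpha_{\rm ERM}.$$

**Previous results.** Feldman, Mironov, Talwar and Thakurta [1] showed that hiding the iterates of noisy SGD amplifies privacy. Asoodeh, Diaz and Calmon [2] recast this through contraction coefficients of Markov kernels. Feldman, Koren and Talwar [5] used hidden iterates to attain $\alpha_{\rm SCO}$ with $O(n)$ queries. All three assume smooth losses.

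Without smoothness, the first subquadratic bounds were obtained in [6, 7]. These include $\tilde O(n^2\varepsilon/\sqrt d)$ for SCO [6]. Carmon et al. [8] attained $\tilde O(\alpha_{\rm SCO})$ with
$$\tilde O\big(\min\{n,n^2\varepsilon^2/d\}+\min\{(nd)^{2/3}/\varepsilon,\ n^{4/3}\varepsilon^{1/3}\}\big)$$
queries. This is nearly linear for $n\gtrsim d^2/\varepsilon^3$. They asked for a nearly linear bound throughout $n\gtrsim d/\varepsilon^2$, the regime in which privacy has no statistical cost.

Menart and Nikolov [9] proved that ERM to accuracy $\alpha$ needs $\tilde\Omega(\sqrt d/\alpha+\min\{\alpha^{-2},n\})$ queries for every private algorithm. They also studied *private-oracle* methods, which see minibatch gradients only through $O(1)$-zCDP messages, as DP-SGD does. These need $\tilde\Omega(\min\{\sqrt d/\alpha^2,d\})$ queries when $d\gtrsim\alpha^{-2}$.

**Theorem 1.** *There are $(\varepsilon,\delta)$-DP algorithms with expected excess empirical risk $O(\alpha_{\rm ERM})$ and expected excess population risk $O(\alpha_{\rm SCO})$, respectively. Each makes $\tilde O(n+\sqrt{nd})$ queries in expectation.*

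*For SCO with $\alpha=\alpha_{\rm SCO}\le1$, it suffices to make $\tilde O(\alpha^{-2}+d^{3/4}\alpha^{-1/2})$ queries. When $d\le\alpha^{-2}$ this is $\tilde O(\alpha^{-2})$, the optimal complexity without privacy.*

For constant $\varepsilon$, ignoring logarithms, the SCO bounds compare as follows.

| Dimension | Previous best | Theorem 1 |
|---|---|---|
| $d\le\sqrt n$ | $n$ | $n$ |
| $\sqrt n\le d\le n$ | $(nd)^{2/3}$ | $n$ (optimal) |
| $n\le d\le n^{4/3}$ | $n^{4/3}$ | $\sqrt{nd}$ |
| $n^{4/3}\le d\le n^{3/2}$ | $n^2/\sqrt d$ | $\sqrt{nd}$ |

Theorem 1 answers the question of [8], with no logarithmic loss in the risk. For constant $\varepsilon$ it has three further consequences.

- The ERM bound is also optimal up to logarithms for all $d\le n$, by [9].
- Hiding the iterates provably saves a polynomial factor for non-smooth losses. At $d=n^{4/3}$, private-oracle methods need $\tilde\Omega(n^{4/3})$ queries, while we use $\tilde O(n^{7/6})$.
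- Together with [6], the worst case over $d$ falls from $n^{4/3}$ to $n^{5/4}$.

We do not determine whether $\tilde O(n)$ queries suffice when $d\gg n$. We count queries and assume exact real arithmetic, including evaluation of explicit univariate functions.

**Method and credit.** As in [2], privacy comes from contraction of a divergence along hidden iterates. We prove contraction toward a fixed private distribution, a modified version of the regularized exponential mechanism of Gopi, Lee and Liu [10]. There are three steps.

1. We analyze a momentum method that uses one subgradient at a time (Section 3). It is a velocity-jump process, related to those in [11]. Our analysis adapts Lu's idea [12] of differentiating the squared Wasserstein distance twice to obtain entropy decay; see also [13].
2. We subtract from each loss its tangent at an anchor point, as in variance reduction, and slightly bend the nonnegative residual. An auxiliary coordinate tracks each residual. A residual of mean $m$ then needs only $\tilde O(1+\sqrt m)$ queries (Section 4).
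3. We choose the anchors privately so that the residuals sum to $O(d)$ in expectation. Cauchy–Schwarz gives the bound (Section 5).

## 2. Standard facts

For a convex function, $\nabla$ denotes a fixed measurable choice of subgradient. Write $\mathrm{Ent}(q)=-\int q\log q$. Let $y\sim\pi\propto e^{-U}$ on $\mathbb R^D$, where $U$ is $|z-a|^2/2$ plus a convex Lipschitz function.

**(F1)** (Bakry–Émery.) We have $\mathrm{KL}(q\|\pi)\le\frac12\mathbb E_q|\nabla\log(q/\pi)|^2$, and every 1-Lipschitz function of $y$ is 1-subgaussian about its mean. Integration by parts gives $\mathbb E\langle\nabla U(y),y-y_0\rangle=D$ for every $y_0$. In particular $\mathbb E|y-\arg\min U|^2\le D$.

**(F2)** If $\mathrm{KL}(q\|\pi)<\infty$, the $W_2$-optimal coupling of $z\sim q$ and $y$ satisfies
$$\mathbb E[U(z)-U(y)-\langle\nabla U(y),z-y\rangle]\le \mathrm{KL}(q\|\pi).$$
Indeed, entropy is concave along the laws $q_t$ of $y+t(z-y)$ [14]. Hence
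$$0\le\mathrm{KL}(q_t\|\pi)\le\mathbb E[U(y+t(z-y))-U(y)]+t(\mathrm{Ent}(\pi)-\mathrm{Ent}(q)).$$
Divide by $t$ and let $t\downarrow0$. In particular $W_2^2(q,\pi)\le2\,\mathrm{KL}(q\|\pi)$.

**(F3)** (Caffarelli's contraction theorem, in the form of [15].) If $q$ has finite second moment and $q(z)e^{|z|^2/(2\sigma^2)}$ is log-convex, then the Brenier map from $q$ to $\pi$ is $1/\sigma$-Lipschitz. The log-convexity condition holds for any convolution with $N(0,\sigma^2I)$.

**(F4)** [10] If $V,V'$ are $\lambda$-strongly convex and $V-V'$ is $G$-Lipschitz, the laws proportional to $e^{-V}$ and $e^{-V'}$ satisfy $G/\sqrt\lambda$-Gaussian DP (GDP). Squared GDP parameters add under adaptive composition [16]. Also, $\varrho$-GDP implies $(\varrho^2/2+\varrho\sqrt{2\log(1/\delta)},\delta)$-DP.

## 3. Entropy contraction without smoothness

Let $\pi\propto e^{-U}$ on $\mathbb R^D$, where $U(z)=\frac12|z-a|^2+\sum_{i=1}^nU_i(z)$ and each $U_i$ is convex and $G_i$-Lipschitz. Fix $M\ge3$, $\tau\in(0,1/4]$ and rates $B_i\ge MG_i/\tau$. Define
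$$\omega(s)=s-\log(1+e^{s-M})+\log(1+e^{-s-M}).$$
This function is odd, increasing and bounded by $M$ in absolute value.

**The process.** Start from $(z,v)\sim N(a,I)\otimes N(0,I)$. Between events, follow the rotation $\dot z=v$, $\dot v=-(z-a)$. Events come from independent Poisson clocks.

- *Refresh*, at rate 1. Replace $v$ by $\frac12v+\frac{\sqrt3}2Z$, where $Z\sim N(0,I)$ is fresh.
- *Kick $i$*, at rate $2B_i$. Query $\nabla U_i(z)$ and put $\theta=|\nabla U_i(z)|/B_i$. Let $s$ be the component of $v$ along $\nabla U_i(z)$, with $s=0$ if $\theta=0$. With probability $(1+\theta\omega(s))/2$, replace $v$ by $v-X\nabla U_i(z)/B_i$, where $X\sim\mathrm{Exp}(1)$ is fresh.

Note that $|\theta\omega|\le\tau$ and $\theta\le1/12$. Let $p_t$ be the joint density at time $t$, and $q_t$ its $z$-marginal. Put
$$H(t)=\mathrm{KL}(p_t\|\pi\otimes N(0,I)),\qquad\iota=e^{-M}\sum_iB_i.$$

**Theorem 2.** *Suppose there are functions $e_i\ge0$ and a number $\Gamma$ with the following properties.*

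*(A) For all $i,z,y$ and $|r|\le\tau$,*
$$U_i(z)-U_i(y)\le(1+r)\langle\nabla U_i(z),z-y\rangle+B_ir^2+e_i(z)+e_i(y).$$

*(B) For every law $q$, $\ \mathbb E_q\sum_ie_i\le\frac12\mathrm{KL}(q\|\pi)+\Gamma$.*

*Then $H(40k)\le2^{-k}(\sum_iG_i)^2+8\Gamma+120\iota$ for every integer $k\ge0$.*

We first record the regularity needed for the proof. The rotation preserves Lebesgue measure and $p_0$. In the rotating frame, the density solves a linear equation whose generator is bounded on $L^1$ and on $L^\infty$. So on bounded time intervals, $p_t$ is continuous in $L^1$ and satisfies $c\,p_0\le p_t\le C$. All its moments are bounded there, since jump rates are bounded and kicks have exponential tails. Thus $|\log p_t|\le C(1+|z|^2+|v|^2)$, so $H$ is absolutely continuous and can be differentiated under the integral.

Split $H=H_z+H_v$, where $H_z=\mathrm{KL}(q_t\|\pi)$ and $H_v$ is the conditional divergence of $v$ given $z$. With $\theta,s$ as in kick $i$, define
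$$r_i(z)=\mathbb E[\theta\omega(s)\mid z]\in[-\tau,\tau],\qquad \mathcal R=\sum_iB_i\,\mathbb Er_i^2,\qquad\mathcal P=\tfrac34H_v+\tfrac13\mathcal R.$$

**Lemma 3.** *For almost every $t$, $\ H'\le-\mathcal P+\iota$.*

*Proof.* The rotation preserves entropy and $|z-a|^2+|v|^2$. Its contribution to $H'$ is therefore $\sum_i\mathbb E\langle\nabla U_i,v\rangle$.

A refresh multiplies the divergence from $N(0,I)$ by at most $1/4$, by the Gaussian log-Sobolev inequality. By convexity of KL, refreshes contribute at most $-\frac34H_v$.

Fix $i$, and fix $z$ with $\theta>0$. Put $\nu(s)=1+\theta\omega(s)$. Let $v'$ be the kicked velocity, whose component is $s'=s-\theta X$. Choose $\Omega$ with $\Omega'=\omega$, and set
$$J(s)=s^2/2-\Omega(s),\qquad R(v)=p_t(z,v)e^{\Omega(s)}.$$
Since $\langle\nabla U_i,v\rangle=B_i\theta s$, the total contribution of index $i$, conditional on $z$, is $B_i$ times
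$$\mathbb E\Big[\theta\omega(s)+\nu(s)\log\frac{R(v')}{R(v)}\Big]+\mathbb E\big[\theta J'(s)+\nu(s)(J(s')-J(s))\big].\tag{1}$$

For the first term, note that
$$\int_{s'}^\infty e^{-\Omega(s)}\nu(s)\,\theta^{-1}e^{-(s-s')/\theta}\,ds=e^{-\Omega(s')},$$
because the integrand is $-\partial_se^{-\Omega(s)-(s-s')/\theta}$. Hence $\mathbb E[\nu R(v')/R(v)]=1$, while $\mathbb E\nu=1+r_i$. Jensen's inequality with weights $\nu/(1+r_i)$ bounds the first term of (1) by
$$r_i-(1+r_i)\log(1+r_i)\le-r_i^2/3.$$

For the second term, apply the identity $\mathbb E_Xk(s-\theta X)=k(s)-\theta\,\mathbb E_Xk'(s-\theta X)$ twice. At fixed $s$, that term equals
$$\theta^2\big[-\omega(s)J'(s)+\nu(s)\,\mathbb E_XJ''(s-\theta X)\big].$$
Here $J''(s)=L(s-M)+L(-s-M)$, with $L(u)=e^u/(1+e^u)$. Since $|(\log J'')'|\le1$, we have
$$\nu\,\mathbb E_XJ''(s-\theta X)\le\frac{1+\tau}{1-\theta}J''(s)\le2J''(s).$$

It remains to bound the even function $2J''-\omega J'$. For $|s|\le3$ we have $\omega J'\ge0$ and $2J''\le4e^{3-M}$. For $s\ge3$ we have $\omega\ge2$ and $J'\ge0$. There $\log(1+e^u)\ge L(u)$ also gives $J'\ge J''-2e^{-M}$. Thus $2J''-\omega J'\le81e^{-M}$ everywhere. Since $\theta\le1/12$, the second term of (1) is at most $e^{-M}$. ∎

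Now fix $\sigma\in(0,1]$. Let $\tilde z=z+\sigma Z$, with $Z$ an independent standard Gaussian, and call its law $\tilde q_t$. Let $\nabla\psi_t$ be the Brenier map from $\tilde q_t$ to $\pi$. Put
$$y=\nabla\psi_t(\tilde z),\qquad w(t)=\tfrac12W_2^2(\tilde q_t,\pi).$$
The mean acceleration of the process is
$$\mathsf a(z,v)=-(z-a)-\tfrac12v-\sum_i(1+\theta_i\omega(s_i))\nabla U_i(z).$$

**Lemma 4.** *For every $t>0$,*
$$\limsup_{\Delta\downarrow0}\frac{w(t+\Delta)+w(t-\Delta)-2w(t)}{\Delta^2}\le2H_v+\mathrm{Ent}(\tilde q_t)-\mathrm{Ent}(\pi)+\mathbb E\langle\mathsf a,z-y\rangle.$$

*Proof.* Write $w=\frac12\mathbb E|\tilde z|^2+\frac12\mathbb E|y|^2-\Psi$, where
$$\Psi(t)=\mathbb E\langle\tilde z,y\rangle=\mathbb E\psi_t(\tilde z)+\mathbb E_\pi\psi_t^*.$$
Unsubscripted variables are taken at time $t$. Set $\psi_\pm=\psi_{t\pm\Delta}$, $A=\nabla^2\psi_t(\tilde z)$, $u=\mathbb E[v\mid\tilde z]$ and $\Theta=\mathrm{Cov}(v\mid\tilde z)$.

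By (F3), the maps $\nabla\psi_\pm$ are $1/\sigma$-Lipschitz. Their values at 0 are bounded, since they push laws with bounded moments to $\pi$. By Arzelà–Ascoli and uniqueness of Brenier maps, they converge locally uniformly to $\nabla\psi_t$. So $\nabla^2\psi_\pm\to\nabla^2\psi_t$ weak-$*$ in $L^\infty$.

For a fixed $\psi$ with Lipschitz gradient,
$$\frac d{dt}\mathbb E\psi(\tilde z)=\mathbb E\langle\nabla\psi(\tilde z),v\rangle,\qquad\frac{d^2}{dt^2}\mathbb E\psi(\tilde z)=\mathbb E\big[v^\top\nabla^2\psi(\tilde z)v+\langle\nabla\psi(\tilde z),\mathsf a\rangle\big].$$
The last expression is continuous in $t$, uniformly over the functions $\psi_\pm$, by the regularity of $p_t$. Therefore
$$\mathbb E\psi_\pm(\tilde z_{t\pm\Delta})=\mathbb E\psi_\pm(\tilde z)\pm\Delta\,\mathbb E\langle\nabla\psi_\pm(\tilde z),u\rangle+\tfrac{\Delta^2}2\mathbb E[v^\top Av+\langle y,\mathsf a\rangle]+o(\Delta^2).\tag2$$

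We also have
$$\mathbb E\psi_\pm(\tilde z\pm\Delta u)=\mathbb E\psi_\pm(\tilde z)\pm\Delta\,\mathbb E\langle\nabla\psi_\pm(\tilde z),u\rangle+\tfrac{\Delta^2}2\mathbb E[u^\top Au]+o(\Delta^2).\tag3$$
For a smooth compactly supported field $u_0$ in place of $u$, this follows from Taylor's formula, a change of variables and weak-$*$ convergence. It extends to $u\in L^2(\tilde q_t)$ by density, because the two Taylor remainders differ by at most $\Delta^2\sigma^{-1}\max(|u|,|u_0|)\,|u-u_0|$.

Subtract (3) from (2), and use $\psi_\pm(\tilde z\pm\Delta u)+\psi_\pm^*(y)\ge\langle\tilde z\pm\Delta u,y\rangle$. Summing over both signs gives
$$\Psi(t+\Delta)+\Psi(t-\Delta)-2\Psi(t)\ge\Delta^2\,\mathbb E[\mathrm{tr}(A\Theta)+\langle y,\mathsf a\rangle]+o(\Delta^2).$$
Since $(\frac12\mathbb E|\tilde z|^2)''=\mathbb E[|v|^2+\langle z,\mathsf a\rangle]$, the limsup is at most
$$\mathbb E[|v|^2-\mathrm{tr}(A\Theta)]+\mathbb E\langle\mathsf a,z-y\rangle.$$

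Now $\mathrm{tr}(A\Theta)\ge D+\log\det A+\log\det\Theta$. The change-of-variables formula for Brenier maps [14] gives $\mathbb E\log\det A=\mathrm{Ent}(\pi)-\mathrm{Ent}(\tilde q_t)$. Finally, Gaussians maximize entropy at a given covariance, and KL is convex, so
$$\mathbb E[|v|^2-D-\log\det\Theta]\le2\,\mathbb E\,\mathrm{KL}\big(\mathrm{law}(v\mid\tilde z)\,\|\,N(0,I)\big)\le2H_v.\qquad∎$$

*Proof of Theorem 2.* Given $z$, the variables $v$ and $y$ are independent. With $\bar v=\mathbb E[v\mid z]$, this gives
$$\mathbb E\langle\mathsf a,z-y\rangle=-\mathbb E\Big\langle z-a+\tfrac12\bar v+\sum_i(1+r_i)\nabla U_i(z),\ z-y\Big\rangle.$$
Apply (A) together with
$$\langle z-a,z-y\rangle=\tfrac12\big(|z-a|^2-|y-a|^2+|z-y|^2\big),\qquad\tfrac12|\bar v||z-y|\le\tfrac12|z-y|^2+\tfrac18|\bar v|^2.$$
Then use $\mathbb E|\bar v|^2\le2H_v$, and apply (B) to $q_t$ and to $\pi$. We obtain
$$\mathbb E\langle\mathsf a,z-y\rangle\le-\mathbb E[U(z)-U(y)]+\tfrac14H_v+\mathcal R+\tfrac12H_z+2\Gamma.$$
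Also $H_z=\mathbb E[U(z)-U(y)]+\mathrm{Ent}(\pi)-\mathrm{Ent}(q_t)$. So the right side of Lemma 4 is at most
$$-\tfrac12H+4\mathcal P+2\Gamma+\big(\mathrm{Ent}(\tilde q_t)-\mathrm{Ent}(q_t)\big).\tag4$$

This is bounded on bounded time intervals. By Schwarz's theorem on symmetric second derivatives, the continuous function $w$ is semiconcave there. Hence (4) bounds $w''$ in the sense of distributions.

Integrate over $[0,40]$ against the weight $20-|t-20|$, whose integral is 400. The left side becomes $w(0)-2w(20)+w(40)\ge-2w(20)$. Now let $\sigma\downarrow0$. The last term of (4) is nonnegative and uniformly bounded. It tends to 0, since entropy is upper semicontinuous under $W_2$ convergence. Also $\lim w(20)\le H(20)$ by (F2).

By Lemma 3, both $H(20)$ and $\int_0^{40}\mathcal P$ are at most $H(0)+40\iota$, and $H(t)\ge H(40)-40\iota$ on $[0,40]$. Therefore
$$200\,(H(40)-40\iota)\le82\,(H(0)+40\iota)+800\,\Gamma,$$
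so $H(40)\le\frac12H(0)+4\Gamma+60\iota$. The same argument applies on each later interval of length 40. Finally, $H(0)\le(\sum_iG_i)^2$ by (F1). ∎

## 4. A fast sampler

For a large parameter $N$, put $\ell=\log N$ and $\gamma=1/\ell$, and define
$$\varphi(w)=\int_0^w\Big(\frac54-\frac{(1+r)^{-\gamma}}8\Big)dr\qquad(w\ge0).$$
Then $9/8\le\varphi'\le5/4$ and $\varphi''(w)=\frac\gamma8(1+w)^{-1-\gamma}$.

**Theorem 5.** *Let $W_1,\dots,W_n\ge0$ be convex 1-Lipschitz functions on $\mathbb R^d$ with $W_i(0)=0$. Let $N\ge C_0(nd(1+|a|))^4$, where $C_0$ is a large absolute constant. Define*
$$\mu(x)\propto\exp\Big(-\tfrac12|x-a|^2-\sum_i\varphi(W_i(x))\Big),\qquad S=\sum_i\mathbb E_\mu W_i.$$
*One can sample within total variation $N^{-2}$ of $\mu$ using $\ell^{O(1)}(n+\sqrt{nS})$ queries in expectation, without knowing $S$.*

Set $\kappa=c_1/\ell$, $\tau=c_2\kappa$ and $M=\ell^2$. We choose $c_1$ small, then $c_2$ small, then $C_0$ large. Constants $C,c$ do not depend on these choices. We write $\mathrm{negl}$ for a quantity at most $N^{O(1)}e^{-\Omega(\ell^2)}$, where the implied constants may depend on $c_1,c_2$.

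The mode of $\mu$ is within $5n/4$ of $a$. So (F1) gives
$$\mathbb E_\mu W_i\le N^{1/4},\qquad S\le\sqrt N,\qquad\mu(|W_i-\mathbb E_\mu W_i|>r)\le2e^{-r^2/2}.\tag5$$

### 4.1 Doubling a residual costs entropy

Let $x\sim q$ and $y\sim\mu$ be coupled as in (F2). Put $w_i=W_i(x)$, $w_i'=W_i(y)$ and $\hat w_i=\max(w_i,w_i')$. Call $i$ *far* if $\hat w_i\ge1$ and $\hat w_i\ge2\min(w_i,w_i')$.

**Lemma 6.** $\ \mathbb E\sum_{i\text{ far}}\hat w_i\le C\ell\,\mathrm{KL}(q\|\mu)+\mathrm{negl}$.

*Proof.* By (F2) and convexity of the $W_i$,
$$\mathrm{KL}(q\|\mu)\ge\tfrac12\mathbb E|x-y|^2+\sum_i\mathbb E\big[\varphi(w_i)-\varphi(w_i')-\varphi'(w_i')(w_i-w_i')\big].$$
The bracket is the integral of $|w_i-r|\varphi''(r)$ over the interval between $w_i$ and $w_i'$. For $r\le2N$ we have $\varphi''(r)\ge c\gamma/(1+r)$.

Suppose $i$ is far and $w_i'\le N$. If $w_i'\ge2w_i$, integrate over $[3w_i'/4,w_i']$. If $w_i\ge2w_i'$, integrate over $[t/2,3t/4]$ with $t=\min(w_i,2N)$. In both cases the bracket is at least $c\gamma\hat w_i$.

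For indices with $w_i'>N$, use $\hat w_i\le w_i'+|x-y|$. By (5), they contribute at most
$$\mathrm{negl}+\tfrac12\mathbb E|x-y|^2+\tfrac12n^2\Pr(\max_iw_i'>N)\le\mathrm{KL}(q\|\mu)+\mathrm{negl}.\qquad∎$$

For thresholds $m=(m_i)$ with $m_i\ge1$, define the *deficit*
$$\mathcal D(m)=\sum_i\mathbb E_\mu\big[W_i\mathbf 1\{W_i>m_i/2\}\big].$$
If $w_i\ge1$ and $i$ is not far, then $w_i'>w_i/2$. So Lemma 6 implies
$$\sum_i\mathbb E_q\big[W_i\mathbf 1\{W_i>m_i\}\big]\le2\mathcal D(m)+C\ell\,\mathrm{KL}(q\|\mu)+\mathrm{negl},\tag6$$
$$\sum_i\mathbb E_qW_i\le n+2S+C\ell\,\mathrm{KL}(q\|\mu)+\mathrm{negl}.\tag7$$

### 4.2 An exact convex lift

Fix $b\in[\ell^3,\sqrt N]$, so that $\kappa b\ge c_1\ell^2\ge1$. Let $h$ be the Huber function: $h(u)=\kappa u^2/(2b)$ for $|u|\le b$, and $h(u)=\kappa(|u|-b/2)$ otherwise. Define
$$\chi(s)=\mathrm{const}-\log\int\exp\Big(-\frac{t^2}{2b^2}-h(s-t)\Big)dt,\qquad\chi(0)=0.$$
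This function is smooth and even, and it is convex by Prékopa's theorem. Let $P_s$ be the law of $t$ with density proportional to the integrand. By (F1), $P_s$ is $b$-subgaussian. Define $g:[0,\infty)\to[0,\infty)$ by
$$g(w)+\chi(g(w))=\varphi(w).$$

**Lemma 7.** *The function $g$ is convex, with $g(0)=0$ and $1\le g'\le5/4$.*

*Proof.* Differentiate the integral in the variable $t$, and again after substituting $u=s-t$. For $s\ge0$ this gives
$$\chi'(s)=\mathbb E\,h'(s-t)=\frac{\mathbb Et}{b^2}\in[0,\kappa],\qquad\chi''(s)\le\min\Big\{\frac1{b^2},\ \frac\kappa bP_s(|s-t|\le b)\Big\}.$$
If $s\ge4\kappa b^2$, then $s-b-\mathbb Et\ge s/2$, so the last probability is at most $e^{-s^2/(8b^2)}$. Use the first bound on $\chi''$ below this threshold and the second above it. Since $b^{2\gamma}\le e$, both give
$$\chi''(s)\le C\kappa(1+s)^{-1-\gamma}.$$

Since $\kappa\le1/8$, we have $g'=\varphi'/(1+\chi'(g))\in[1,5/4]$, and so $g(w)\ge w$. For small $c_1$,
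$$(1+\chi'(g))g''=\varphi''-\chi''(g)g'^2\ge(\gamma/8-2C\kappa)(1+w)^{-1-\gamma}\ge0.\qquad∎$$

Put $m_{\min}=\kappa\ell^6/5$ and $m_{\max}=\kappa N/5$. Given thresholds $m_i\in[m_{\min},m_{\max}]$, let $b_i=\sqrt{5m_i/\kappa}$, with corresponding functions $h_i$ and $g_i$. For $z=(x,\xi)\in\mathbb R^{d+n}$, set
$$t_i=b_i\xi_i,\qquad u_i=g_i(W_i(x))-t_i,\qquad U_i=u_i+h_i(u_i),$$
$$\pi(z)\propto\exp\Big(-\tfrac12|x-a|^2-\tfrac12\sum_i(\xi_i+b_i)^2-\sum_iU_i(z)\Big).$$
Each $u_i$ is convex, so each $U_i$ is convex. It is also $2b_i$-Lipschitz, and one query to $W_i$ determines $\nabla U_i$.

Up to a constant, the terms of the potential involving index $i$ sum to $s+t_i^2/(2b_i^2)+h_i(s-t_i)$, where $s=g_i(W_i(x))$. Thus, given $x$, the $t_i$ are independent with the corresponding laws $P_s$. Integrating them out leaves $s+\chi(s)=\varphi(W_i(x))$. So **the $x$-marginal of $\pi$ is exactly $\mu$, for every choice of thresholds.**

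**Lemma 8.** *Run the process of Section 3 on $\pi$, with $B_i=2Mb_i/\tau$, for time $40\lceil\ell^2\rceil$. This uses $\ell^{O(1)}\sum_i\sqrt{m_i}$ queries in expectation. The law $q^m$ of the final $x$ satisfies*
$$\mathrm{KL}(q^m\|\mu)\le C\tau\,\mathcal D(m)+\mathrm{negl}.$$

*Proof.* We check the hypotheses of Theorem 2 with $e_i=4\tau|u_i|\mathbf 1\{|u_i|>b_i\}$. We drop the index $i$ where possible.

*(A).* Let $u=u_i(z)$, $u'=u_i(y)$ and $\Delta=u-u'$. Convexity of $u_i$ gives $\langle\nabla U_i(z),z-y\rangle\ge(1+h'(u))\Delta$. Hence
$$(1+r)\langle\nabla U_i(z),z-y\rangle-U_i(z)+U_i(y)\ge\big[h(u')-h(u)+h'(u)\Delta\big]-2|r\Delta|.$$
The bracket is nonnegative. If $|u|,|u'|\le b$, it equals $\kappa\Delta^2/(2b)\ge\Delta^2/B_i$, and $2|r\Delta|\le B_ir^2+\Delta^2/B_i$. Otherwise $2|r\Delta|\le4\tau\max(|u|,|u'|)\le e_i(z)+e_i(y)$.

*(B).* The Donsker–Varadhan inequality, applied conditionally on $x$, gives
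$$\mathbb E_q\sum_ie_i\le\tfrac14\mathrm{KL}(q\|\pi)+\tfrac14\sum_i\mathbb E_q\log\mathbb E_\pi[e^{4e_i}\mid x].$$
Take $c_2\le1/128$, so that $16\tau\le\kappa/8$. Write $s=g(W(x))$.

If $W(x)\le m$, then $0\le s\le\kappa b^2/4$. The conditional density of $u$ is proportional to $\exp(su/b^2-u^2/(2b^2)-h(u))$. The integral of this expression is at least $1/2$, as one sees by integrating over $[0,1]$. Since $h(u)\ge\kappa|u|/2$ for $|u|>b$,
$$\mathbb E_\pi[e^{4e_i}\mid x]\le1+2\int_{|u|>b}e^{-\kappa|u|/8}du=1+\mathrm{negl}.$$

If $W(x)>m$, then $\kappa b^2<5W(x)$. Subgaussianity and $\mathbb E|u|\le s+\kappa b^2+b$ give
$$\log\mathbb E_\pi[e^{4e_i}\mid x]\le16\tau(s+\kappa b^2+b)+\tfrac12(16\tau b)^2\le C\tau W(x).$$

Now apply (6) to the $x$-marginal of $q$. For small $c_2$ we have $C\tau\ell\le1/4$. This gives (B) with $\Gamma=C\tau\mathcal D(m)+\mathrm{negl}$. The other two terms in the conclusion of Theorem 2 are negligible. ∎

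### 4.3 Learning the thresholds

*Proof of Theorem 5.* Start with $m_i=m_{\min}$ for all $i$. Repeat the following $\lceil\ell^2\rceil$ times, and return the last $x$.

1. Draw $x\sim q^m$ by a fresh run of Lemma 8.
2. Replace each $m_i$ by $m_i^+=\min\{m_{\max},\ m_{\min}+4W_i(x)\}$.

Condition on $m$. Couple $x$ with $y\sim\mu$ as in Lemma 6, and let $y''\sim\mu$ be independent of both. Then
$$\mathbb E\,\mathcal D(m^+)=\sum_i\mathbb E\big[W_i(y'')\mathbf 1\{W_i(y'')>m_i^+/2\}\big].$$
By (5), at negligible cost we may assume that $W_i(y'')\le m_{\max}/2$ and $|W_i(y'')-w_i'|\le2\ell$ for all $i$. If also $W_i(y'')>m_i^+/2$, then $m_i^+=m_{\min}+4w_i$. Since $m_{\min}\ge8\ell$, it follows that $w_i'\ge2w_i+2\ell$. So $i$ is far and $W_i(y'')\le2w_i'$.

For small $c_2$, Lemmas 6 and 8 now give
$$\mathbb E\,\mathcal D(m^+)\le C\ell\,\mathrm{KL}(q^m\|\mu)+\mathrm{negl}\le\tfrac12\mathcal D(m)+\mathrm{negl}.$$
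We always have $\mathcal D\le S\le\sqrt N$, so the expected deficit in the last run is negligible. By Lemma 8, convexity of KL and Pinsker's inequality, the output is within total variation $N^{-2}$ of $\mu$.

Finally, (7) and Lemma 8 give $\mathbb E\sum_im_i\le nm_{\min}+C(n+S)$ in every run. The query bound follows from $\mathbb E\sum_i\sqrt{m_i}\le(n\,\mathbb E\sum_im_i)^{1/2}$. ∎

The thresholds and intermediate states need not be private. The target $\mu$ does not depend on them.

## 5. Private optimization

Let $\zeta=\varepsilon/(40\sqrt{\log(2/\delta)})$. Put $f_i=f(\cdot;s_i)+\mathrm{dist}(\cdot,\mathcal K)$, which is convex and 2-Lipschitz. For $x_0\in\mathcal K$ and $\lambda\ge1$, let
$$F(x)=\sum_if_i(x)+\frac\lambda2|x-x_0|^2.$$
Since $F(\Pi x)\le F(x)$, the minimizer $x^*$ lies in $\mathcal K$.

**Proposition 9.** *There is an $(\varepsilon,\delta)$-DP algorithm that makes $(n+\sqrt{nd})\log^{O(1)}(2nd\lambda/\delta)$ queries in expectation and outputs $\hat x\in\mathcal K$ with*
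$$\mathbb EF(\hat x)-F(x^*)\le\frac{3d}{\zeta^2\lambda},\qquad\mathbb E|\hat x-x^*|^2\le\frac{6d}{\zeta^2\lambda^2}.$$

*Proof.* Set $N=(C_1nd\lambda/\delta)^{10}$ for a large constant $C_1$. Let $K=\lceil2\log_2n\rceil+1$ and $\beta_k=2^{k-K}\zeta^2\lambda$. Put $\rho(w)=\varphi(w)-w$, which is convex with $1/8\le\rho'\le1/4$.

*The ideal mechanism.* For $k=1,\dots,K$, define
$$D_i(x)=f_i(x)-f_i(x_{k-1})-\langle\nabla f_i(x_{k-1}),x-x_{k-1}\rangle\ge0,\qquad V(x)=\sum_i\rho(\beta_kD_i(x)).$$
Draw $x_k$ from $\mu_k\propto\exp(-\beta_kF-V)$. Output $\Pi x_K$.

*Privacy of the ideal mechanism.* Given $x_{k-1}$, the potential is $\beta_k\lambda$-strongly convex. Record $i$ enters only through $\beta_kf_i+\rho(\beta_kD_i)$, which is $3\beta_k$-Lipschitz. By (F4), round $k$ is $6\sqrt{\beta_k/\lambda}$-GDP. The squared parameters sum to at most $72\zeta^2$. So the mechanism is $9\zeta$-GDP, and hence $(\varepsilon,\delta/2)$-DP.

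*Accuracy and residual size.* Let $\mathrm{gap}(x)=\langle\nabla F(x),x-x^*\rangle\ge F(x)-F(x^*)$. Let $S_k=\beta_k\sum_i\mathbb E_{\mu_k}D_i$. Given $x_{k-1}$, integration by parts and convexity of $V$ give
$$d=\mathbb E\langle\beta_k\nabla F(x_k)+\nabla V(x_k),x_k-x^*\rangle\ge\beta_k\mathbb E\,\mathrm{gap}(x_k)+\tfrac18S_k-V(x^*).$$
Moreover,
$$V(x^*)\le\tfrac{\beta_k}4\sum_iD_i(x^*)\le\tfrac{\beta_k}4\big[F(x^*)-F(x_{k-1})+\mathrm{gap}(x_{k-1})\big]\le\tfrac{\beta_k}4\mathrm{gap}(x_{k-1}).$$
Thus $E_k=\beta_k\mathbb E\,\mathrm{gap}(x_k)$ satisfies
$$E_k+\tfrac18\mathbb ES_k\le d+\tfrac12E_{k-1}.$$
Since $\mathrm{gap}(x_0)\le4n^2/\lambda$, we have $E_0\le1$. By induction,
$$E_k\le2d,\qquad\mathbb ES_k\le16d.\tag8$$

*Implementation.* Substitute $x=x_{k-1}+x'/\sqrt{\beta_k\lambda}$. In the variable $x'$, the law $\mu_k$ has the form in Theorem 5, with
$$W_i=\beta_kD_i,\qquad a=\sqrt{\beta_k\lambda}\,(x_0-x_{k-1})-\sqrt{\beta_k/\lambda}\sum_i\nabla f_i(x_{k-1}).$$
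Each $W_i$ is Lipschitz with constant $4\sqrt{\beta_k/\lambda}\le4\zeta\le1$. Computing the tangents takes $n$ queries.

Use Theorem 5 in each round, but stop and output $x_0$ if $\sqrt{\beta_k\lambda}\,|x_k-x_0|>n+\sqrt d+\ell$. This ensures $|a|\le2(n+\sqrt d+\ell)$ in every call, so the hypothesis on $N$ holds.

The mode of $\mu_k$ is within $3n/\lambda$ of $x_0$. By (F1), an ideal sample triggers the stop with probability at most $e^{-\ell^2/2}\le N^{-2}$. So the actual and ideal runs can be coupled to agree except with probability $\eta=2K/N^2$.

It follows that the actual algorithm is $(\varepsilon,\delta/2+(1+e^\varepsilon)\eta)$-DP, and hence $(\varepsilon,\delta)$-DP. By (8),
$$\mathbb EF(\hat x)-F(x^*)\le\frac{2d}{\zeta^2\lambda}+\eta(n+\lambda)\le\frac{3d}{\zeta^2\lambda}.$$
Strong convexity gives the distance bound. By (5) and (8), the parameter $S$ in each actual call has expectation at most $16d+\eta\sqrt N\le17d$. Theorem 5 and Jensen's inequality give the query bound. ∎

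### Proof of Theorem 1

*ERM.* Apply Proposition 9 with $\lambda=\sqrt d/\zeta$. The expected excess empirical risk is at most
$$\frac1n\Big(\frac{3d}{\zeta^2\lambda}+\frac\lambda2\Big)=O(\alpha_{\rm ERM}).$$

*SCO.* We use the localization scheme of [5]. Assume $n\ge2$, and let $\bar f$ be the population risk. Set $J=\lfloor\log_2n\rfloor$ and $\lambda=\sqrt n+\sqrt d/\zeta$, and fix $\hat x_0\in\mathcal K$.

For $j=1,\dots,J$, apply Proposition 9 to a fresh batch of $n_j=\lfloor n/2^j\rfloor$ records, with center $\hat x_{j-1}$ and parameter $\lambda_j=4^j\lambda$. Call the output $\hat x_j$ and the exact minimizer $x_j^*$. The batches are disjoint, so $\hat x_J$ is $(\varepsilon,\delta)$-DP. The total cost is $\tilde O(n+\sqrt{nd})$.

Replacing one record of batch $j$ moves $x_j^*$ by at most $2/\lambda_j$. By the standard stability argument [17], its expected generalization gap is at most $2/\lambda_j$. Let $x_0^*$ minimize $\bar f$ on $\mathcal K$. Since $x_{j-1}^*$ is independent of batch $j$, optimality of $x_j^*$ gives
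$$\mathbb E[\bar f(x_j^*)-\bar f(x_{j-1}^*)]\le\frac{\lambda_j}{2n_j}\mathbb E|x_{j-1}^*-\hat x_{j-1}|^2+\frac2{\lambda_j}.$$
The first term is $O(\lambda/n)$ for $j=1$. By Proposition 9, it is $O(2^{-j}d/(\zeta^2n\lambda))$ for $j\ge2$. Also $\mathbb E|\hat x_J-x_J^*|=O(n^{-2})$. Summing,
$$\mathbb E\bar f(\hat x_J)-\bar f(x_0^*)=O\Big(\frac\lambda n+\frac1\lambda+\frac d{\zeta^2n\lambda}\Big)=O(\alpha_{\rm SCO}).$$

*The bound in terms of $\alpha$.* Run this algorithm on a uniformly random subset of $n'=\lceil\max(n\varepsilon,\alpha^{-2})\rceil\le n$ records, with privacy parameter $\varepsilon'=n\varepsilon/(2n')\le1/2$. Subsampling [18] gives $(\log(1+\frac{n'}n(e^{\varepsilon'}-1)),\delta)$-DP, and hence $(\varepsilon,\delta)$-DP. The risk remains $O(\alpha)$.

Since $n'=\tilde O(\alpha^{-2}+\sqrt d/\alpha)$, the cost is $\tilde O(\alpha^{-2}+\sqrt d/\alpha+d^{3/4}\alpha^{-1/2})$. The middle term is a weighted geometric mean of the other two, so it can be dropped. ∎
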